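\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumitem}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black,urlcolor=black]{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\val}{val}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
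\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{quest}[thm]{Question}
\setlist[enumerate]{leftmargin=*,label=(\roman*),font=\normalfont}

\title{Xu's Theorem for Plane Curves over the Rational Numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A theorem of Xu says that a very general complex plane curve of degree $d$ meets every other curve in at least $d-2$ distinct points. The theorem excludes countably many subvarieties of the parameter space, so it gives no example over a number field. For every $d\geqslant 10$, we show that a positive proportion of the plane curves of degree $d$ over $\Q$ have this property.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two plane curves of degrees $d$ and $e$ without a common component meet in $de$ points, counted with multiplicity. The number of distinct points can be much smaller. If the first curve is smooth, an intersection supported on few points gives a linear relation among these points in its Jacobian.

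\subsection{Background and Motivation}
Every smooth plane curve of degree $d\geqslant 3$ has a flex, and the tangent line there meets the curve in at most $d-2$ points. For a very general curve, Xu showed that no curve of any degree does better.

\begin{thm}[{\cite{Xu}}]\label{thm:xu}
A very general complex plane curve $C$ of degree $d\geqslant 3$ meets every plane curve not containing $C$ in at least $d-2$ distinct points.
\end{thm}

Each possible list of intersection multiplicities excludes a proper subvariety of the space of plane curves. These subvarieties are defined over $\Qb$, and a priori their union could contain every algebraic point.

\begin{quest}\label{quest}
Does the conclusion of Theorem~\ref{thm:xu} hold for some curve of degree $d$ defined over $\Q$, or at least over $\Qb$?
\end{quest}

In the next dimension, the analogous question is expected to have a negative answer. By a theorem of Voisin \cite{Voisin}, no two distinct points on a very general surface of degree at least seven in $\PP^3$ are rationally equivalent. For a smooth surface in $\PP^3$ defined over $\Qb$, however, the Bloch--Beilinson conjectures predict that all algebraic points are rationally equivalent.

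The closest earlier results that we know are due to Koll\'ar. He found a smooth projective curve over $\Qb$ with an ample line bundle $L$ such that every nonzero section of every positive power of $L$ has at least two distinct zeros \cite[Prop.~161]{Kollar}. For rational curves with $g$ nodes and suitable $L$, he obtained at least $g$ zeros \cite[Cor.~164]{Kollar}. In Question~\ref{quest}, the curve is smooth and the line bundle $\cO_C(1)$ is prescribed. To our knowledge, no example was known for any $d\geqslant 5$.

\subsection{Main results}
Let $C$ be a smooth projective curve of genus $g\geqslant 2$, and put $j(x)\coloneqq[(2g-2)x-K_C]\in J(C)$. We call $C$ \textit{$n$-independent} if the images under $j$ of any $n$ distinct geometric points are linearly independent over $\Z$.

We answer Question~\ref{quest} over $\Q$ in every degree $d\geqslant 10$. Ternary forms with integer coefficients are ordered by the largest absolute value of a coefficient.

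\begin{thm}\label{thm:main}
Let $d\geqslant 10$. A positive proportion of the forms of degree $d$ in $\Z[X_0,X_1,X_2]$ define smooth $(d-3)$-independent curves. Each of these curves meets every complex plane curve not containing it in at least $d-2$ distinct points.
\end{thm}

The same method applies to the moduli space of curves.

\begin{thm}\label{thm:moduli}
Let $g\geqslant 5$. The $\lfloor g/5\rfloor$-independent curves defined over $\Qb$ are Zariski dense in $\mathcal{M}_g$. On such a curve, every nonconstant rational function and every nonzero meromorphic pluricanonical form has more than $g/5$ distinct zeros and poles in total.
\end{thm}

Both results come from a $p$-adic specialization theorem. It applies near a \textit{maximally degenerate} curve, that is, one with a semistable reduction consisting of smooth rational components with at most three nodes each.

\begin{thm}\label{thm:spec}
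Let $K$ be a finite extension of $\Q_p$, and fix a field isomorphism $\Kb\simeq\CC$. Let $\cC\to S$ be a smooth projective family of curves of genus $g$ over a smooth geometrically irreducible $K$-variety, and let $1\leqslant n\leqslant g/5$. Assume that:
\begin{enumerate}
\item the monodromy group of the complex family is Zariski dense in $\Sp_{2g}$;
\item a very general complex fibre is $n$-independent;
\item the fibre over a point $s_0\in S(K)$ is maximally degenerate.
\end{enumerate}
Then there are a compact open neighbourhood $U\subset S(K)$ of $s_0$ and a closed subset $E\subset U$ of measure zero such that $\cC_s$ is $n$-independent for every $s\in U\setminus E$.
\end{thm}

A relation among the points $j(x_i)$ gives a linear relation among their $p$-adic logarithms. We use an Ax--Schanuel theorem of Bl\'azquez-Sanz--Casale--Freitag--Nagloo \cite{BCFN} to show that such a relation cannot persist over an open subset of $S$. Dogra \cite{Dogra} has previously combined $p$-adic integration with functional transcendence to study dependent points in families of curves. The idea of escaping a countable union of subvarieties by showing that it is $p$-adically nowhere dense comes from Maulik--Poonen \cite{MP}.

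The obstacle is that the points $x_i$ may be defined over arbitrarily large extensions of $K$. They range over infinitely many residue discs, and the logarithm is only locally analytic. We show in Proposition~\ref{prop:cover} that, near a maximally degenerate fibre, the family is covered by \textit{finitely many} affinoids on each of which the logarithm is rigid analytic modulo three periods. This builds on an idea of Stoll \cite{Stoll}, developed by Katz--Rabinoff--Zureick-Brown \cite{KRZ}: an abelian integral on an annulus becomes analytic after two linear conditions are imposed on the differential.

\subsection{Further remarks}
The constant five in Theorem~\ref{thm:spec} counts the unknowns attached to each point: its position, its coefficient in the relation, and the coefficients of three periods. For plane curves, the inequality $5(d-3)\leqslant g$ is what forces $d\geqslant 10$. For $4\leqslant d\leqslant 9$, our proof gives only $\lfloor g/5\rfloor+1$ intersection points, so we do not settle Question~\ref{quest} in these degrees.

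Specialization of linear independence is usually proved by bounding heights, as in the work of Habegger \cite{Habegger} and its extension to abelian schemes by Ge \cite{Ge}. Their nondegeneracy hypotheses fail here as soon as $n\geqslant 2$, because the projections of $C^n\subset J(C)^n$ to the factors have positive-dimensional fibres.

Independence also has a consequence that is uniform in the ground field. Let $C$ be one of the curves in Theorem~\ref{thm:main}, and let $k$ be any number field. If $J(C)(k)$ has rank $r\leqslant d-4$, then $C$ has at most $r$ points over $k$, since $r+1$ points would be independent.

\medskip
\noindent\textbf{Structure of this paper.}
Section~\ref{sec:general} treats independence on very general complex curves. Section~\ref{sec:log} describes the $p$-adic logarithm near a maximally degenerate fibre. In Section~\ref{sec:spec}, we establish the required transcendence and measure statements, and then prove Theorems~\ref{thm:spec}, \ref{thm:main} and~\ref{thm:moduli}.

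\medskip
\noindent\textbf{Convention.}
Throughout, $K$ is a finite extension of $\Q_p$, and $\Kb$ is identified with $\CC$ as an abstract field. The valuation is normalized by $\val(p)=1$, and $\Log\colon\Kb^{\ast}\to\Kb$ is the branch of the logarithm with $\Log(p)=0$. Nonarchimedean analytic spaces are Berkovich spaces \cite{Berkovich}, and all affinoids are strict. Measure zero refers to Haar measure in local coordinates.

\section{Independent points on curves}\label{sec:general}

In this section, all curves are complex. We relate independence to intersections of plane curves, and verify hypothesis (ii) of Theorem~\ref{thm:spec} for our two families.

\begin{lem}\label{lem:support}
Let $C$ be $n$-independent, and let $D\neq 0$ be a divisor on $C$ such that $mD\sim kK_C$ for some integers $m>0$ and $k$. Then the support of $D$ has more than $n$ points.

In particular, an $n$-independent smooth plane curve of degree $d\geqslant 4$ meets every curve not containing it in more than $n$ points.
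\end{lem}

\begin{proof}
Write $D=\sum a_ix_i$ with distinct $x_i$ and nonzero $a_i$. Since $m\deg D=k(2g-2)$, we have
\[
m\sum a_i\,j(x_i)=[(2g-2)mD-m(\deg D)K_C]=0.
\]
Hence there are more than $n$ points $x_i$. The second assertion follows from $\omega_C\simeq\cO_C(d-3)$.
\end{proof}

We need a version of Theorem~\ref{thm:xu} that allows multiplicities of either sign. Like Xu's theorem, it follows from a first-order deformation argument.

\begin{prop}\label{prop:plane}
A very general plane curve of degree $d\geqslant 4$ is $(d-3)$-independent.
\end{prop}

\begin{proof}
Fix $1\leqslant m\leqslant d-3$ and nonzero integers $a_1,\dots,a_m$. Consider the variety of tuples $(F,x_1,\dots,x_m)$, where $F$ is a nonsingular form of degree $d$ and the $x_i$ are distinct points of $V(F)$ satisfying $\sum a_ij(x_i)=0$. There are countably many such varieties, so it is enough to show that none dominates the space of forms.

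Suppose that one does. By generic smoothness, it has a holomorphic section near some form $F$. Put $C\coloneqq V(F)$ and $Z\coloneqq x_1+\dots+x_m$. For any form $G$ of degree $d$ and small $t$, the curve $V(F+tG)$ carries a meromorphic section $\Phi_t$ of $\cO((d-3)\sum a_i)$ with divisor $(2g-2)\sum a_ix_i(t)$. We may choose $\Phi_t$ to vary holomorphically with $t$, with $\Phi_0$ independent of $G$. We regard $\Phi_t$ as a homogeneous function on the affine cone over the curve.

Define $\cT$ by the exact sequence
\begin{equation}\label{eq:ext}
0\longrightarrow\cT\longrightarrow\cO_C(1)^{\oplus 3}\xrightarrow{\ dF\ }\cO_C(d)\longrightarrow 0,
\end{equation}
and let $\epsilon\in H^1(C,\cT(-d))$ be its class. Local sections of $\cT$ are the scaling-invariant vector fields on the cone over $C$. Thus there is a homomorphism
\[
\eta\colon\cT\to\cO_C(Z),\qquad w\mapsto w(\Phi_0)/\Phi_0.
\]
It is nonzero, because $\cT$ surjects onto $T_C$ and $\Phi_0$ has a zero or a pole at $x_1$.

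On an open cover of $C$, choose sections $w_\alpha$ of $\cO_C(1)^{\oplus 3}$ with $dF(w_\alpha)=-G$. Along $t=0$, the vector field $\partial_t+w_\alpha$ is tangent to the hypersurface $F+tG=0$. Therefore
\[
f_\alpha\coloneqq\frac{(\partial_t+w_\alpha)\Phi_t}{\Phi_t}\bigg|_{t=0}
\]
is a local section of $\cO_C(Z)$, and $f_\alpha-f_\beta=\eta(w_\alpha-w_\beta)$. This shows that $G\cdot\eta_{\ast}\epsilon=0$ in $H^1(C,\cO_C(Z))$ for every $G$.

By Serre duality, $\eta_{\ast}\epsilon$ is a linear form on $H^0(C,\cO_C(2d-3)(-Z))$ which vanishes on the image of
\[
H^0(C,\cO_C(d))\otimes H^0(C,\cO_C(d-3)(-Z)).
\]
The homogeneous ideal of $m$ points in $\PP^2$ is generated in degrees at most $m\leqslant d-3$, and $C$ is projectively normal. Hence this image is the whole space, and $\eta_{\ast}\epsilon=0$. By \eqref{eq:ext}, the map $\eta$ then extends to $\cO_C(1)^{\oplus 3}$. But there is no nonzero map $\cO_C(1)\to\cO_C(Z)$, since $\deg Z<d$. This contradicts $\eta\neq 0$.
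\end{proof}

\begin{ex}\label{ex:moduli}
A very general curve of genus $g\geqslant 3$ is $(g-2)$-independent. Indeed, up to sign, a relation among $m$ points has the form $\sum b_ix_i\sim kK_C$ with $b_i\neq 0$ and $k\geqslant 0$. The corresponding locus in $\mathcal{M}_{g,m}$ has dimension at most $2g-2+m$. For $k>0$ this is \cite[Thm.~1.1]{BCGGM}, and for $k=0$ it follows by counting branch points with the Riemann--Hurwitz formula. If $m\leqslant g-2$, the locus therefore cannot dominate $\mathcal{M}_g$.
\end{ex}

\section{Logarithms on maximally degenerate curves}\label{sec:log}

Let $\cC\to S$ be a smooth projective family of curves of genus $g\geqslant 2$ over a smooth $K$-variety. Write $\cJ\to S$ for the relative Jacobian and $j\colon\cC\to\cJ$ for the map defined in the introduction. Our goal is to describe $\log\circ j$, on all $\Kb$-points near a maximally degenerate fibre, by finitely many rigid analytic functions.

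\subsection{The logarithm in families}
Let $\cJ^{\natural}\to\cJ$ be the universal vector extension, and set
\[
\cH\coloneqq\Lie(\cJ^{\natural}/S),\qquad\cL\coloneqq\Lie(\cJ/S).
\]
These bundles have ranks $2g$ and $g$, and $\cH$ surjects onto $\cL$. The bundle $\cH$ is the first relative de Rham homology. It carries the Gauss--Manin connection $\nabla$ and a horizontal symplectic form.

The group scheme $\cJ^{\natural}$ has a canonical integrable connection over $S$, which is compatible with the group law and induces $\nabla$ on $\cH$; see \cite{MM} and \cite[Appendix]{BP}. Projection to the vertical tangent spaces gives an algebraic $\cH$-valued one-form $\theta$ on the total space of $\cJ^{\natural}$. For maps $y,y'$ to $\cJ^{\natural}$ over the same map to $S$, and for sections $h$ of the pullback of $\cH$, it satisfies
\begin{equation}\label{eq:theta}
(y+y')^{\ast}\theta=y^{\ast}\theta+y'^{\ast}\theta,\qquad(\exp h)^{\ast}\theta=\nabla h.
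\end{equation}
The second identity is an identity of formal series along the zero section. It therefore holds near that section in both the complex and the $p$-adic setting.

On each fibre of $\cJ$ or $\cJ^{\natural}$, the $p$-adic logarithm is a homomorphism from the group of $\Kb$-points to the Lie algebra. It is given by $\log y=M^{-1}\exp^{-1}(My)$, where the positive integer $M$ is chosen so that $My$ is close to zero. If $y$ varies analytically over a finite extension of $K$, the same $M$ works locally. Thus $\log y$ is locally analytic, and for maps to $\cJ^{\natural}$ we obtain from \eqref{eq:theta} that
\begin{equation}\label{eq:ode}
\nabla(\log y)=y^{\ast}\theta.
\end{equation}

\begin{defn}
A \textit{period} on a $p$-adic polydisc in $S$ is an analytic section of $\cL$ which is the image of a horizontal analytic section of $\cH$.
\end{defn}

\subsection{A finite cover by affinoids}
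We now specify the degeneration that we use.

\begin{defn}
A smooth projective curve over $K$ is \textit{maximally degenerate} if, over a finite extension of $K$, it has a semistable model in which every component of the special fibre is a smooth rational curve containing at most three nodes.
\end{defn}

\begin{ex}\label{ex:honeycomb}
The form
\[
F_0\coloneqq\sum_{a+b+c=d}p^{\,a^2+b^2+c^2}X_0^aX_1^bX_2^c
\]
defines a smooth maximally degenerate curve over $\Q_p$. Indeed, the valuations of its coefficients induce the standard subdivision of the Newton triangle into $d^2$ unimodular triangles. The associated toric degeneration of $\PP^2$ has one plane for each triangle. The closure of $V(F_0)$ meets each plane in a line avoiding the torus-fixed points. It is a semistable model with smooth generic fibre, and its nodes correspond to the interior edges of the subdivision.
\end{ex}

\begin{prop}\label{prop:cover}
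Suppose that the fibre over $s_0\in S(K)$ is maximally degenerate. After a finite extension of $K$, there are a closed polydisc $\D\subset S^{\an}$ centred at $s_0$ and a finite cover of $\cC^{\an}_{\D}$ by affinoids $V_\alpha$ with the following property. For each $\alpha$, there are an analytic section $F_\alpha$ of the pullback of $\cL$ to $V_\alpha$ and three periods $u_{\alpha,1},u_{\alpha,2},u_{\alpha,3}$ on $\D$ such that
\[
\log j(x)-F_\alpha(x)\in\big\langle u_{\alpha,1}(s),u_{\alpha,2}(s),u_{\alpha,3}(s)\big\rangle_{\Kb}
\]
for every $x\in V_\alpha(\Kb)$ with image $s\in\D(\Kb)$.
\end{prop}

The proof uses the uniformization of degenerating abelian varieties; see \cite{BL} and \cite[Ch.~III--IV]{FC}. The Jacobian $\cJ_{s_0}$ has potentially toric reduction. After a finite extension of $K$, the restriction of $\cJ$ to a small polydisc $\D$ around $s_0$ is therefore pulled back from Mumford's totally degenerate family. In particular, there is a homomorphism
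\[
\pi\colon(\Gm^g)^{\an}\times\D\longrightarrow\cJ^{\an}_{\D}
\]
which is the quotient by a lattice. It is a topological covering and a local isomorphism.

\begin{lem}\label{lem:toric}
After shrinking $\D$, there are periods $a_1,\dots,a_g,b_1,\dots,b_g$ such that
\[
\log\pi(z,s)=\sum_{k=1}^g\big(\Log(z_k)\,a_k(s)+\val(z_k)\,b_k(s)\big)
\]
for all $z\in(\Kb^{\ast})^g$ and $s\in\D(\Kb)$.
\end{lem}

\begin{proof}
By additivity, we may restrict $\pi$ to one factor $\Gm^{\an}\times\D$. We first lift this restriction to a homomorphism into $\cJ^{\natural}$. The space $\Gm^{\an}\times\D$ is quasi-Stein, so torsors under vector bundles on it are trivial. Hence there is an analytic lift $\psi$. The function
\[
\beta(z,w)\coloneqq\psi(zw)-\psi(z)-\psi(w)
\]
takes values in the vector group $\ker(\cJ^{\natural}\to\cJ)$ and satisfies
\[
\beta(z,w)+\beta(zw,y)=\beta(z,wy)+\beta(w,y).
\]
Let $\gamma(z)$ be the constant term of $\beta(z,y)$ as a Laurent series in $y$. Taking constant terms gives $\beta(z,w)+\gamma(zw)=\gamma(z)+\gamma(w)$. After replacing $\psi$ by $\psi+\gamma$, we may thus assume that $\psi$ is a homomorphism.

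In coordinates $s_i$ on $\D$, write $\psi^{\ast}\theta=f\,dz/z+\sum g_i\,ds_i$. By \eqref{eq:theta}, we have $g_i(zw,s)=g_i(z,s)+g_i(w,s)$. Comparing Laurent coefficients shows that $g_i=0$. It follows from \eqref{eq:ode} that $\log\psi(c,s)$ is horizontal for every constant $c\in K^{\ast}$. On a smaller polydisc, the sections
\[
a(s)\coloneqq\frac{\log\pi(1+p^2,s)}{\Log(1+p^2)},\qquad b(s)\coloneqq\log\pi(p,s)
\]
are therefore periods.

For fixed $s$, both $\log\pi(z,s)$ and $\Log(z)a(s)+\val(z)b(s)$ are homomorphisms in $z$. On units, the first equals $\Log(z)$ times the derivative of $\pi$ at the identity, since every unit has a power arbitrarily close to $1$. So the two agree on units, and they agree at $p$. Every element of $\Kb^{\ast}$ has a positive power which is a unit times a power of $p$, and the formula follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cover}]
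Put $C\coloneqq\cC_{s_0}$. Enlarge $K$ so that the semistable model, its components and its nodes are all defined over the base. For each component of the special fibre, let $W\subset C^{\an}$ be its preimage under the reduction map. These open sets cover $C^{\an}$.

Suppose that the component contains three nodes. Then $W$ has a coordinate $t$ which identifies it with the complement in $\PP^{1,\an}$ of three closed discs, centred at $0$, $1$ and $\infty$ and contained in their residue classes. The space $W$ is simply connected, so $j|_W$ lifts through $\pi$ to a tuple of units $(z_1,\dots,z_g)$. By the description of units on such a domain \cite[Ch.~2]{FvdP}, we have
\begin{equation}\label{eq:units}
z_k=c_k\,t^{m_k}(1-t)^{m'_k}(1+h_k),\qquad c_k\in K^{\ast},\quad m_k,m'_k\in\Z,
\end{equation}
where $|h_k|<1$ at every point of $W$. If there are fewer than three nodes, the same formula holds with one or both of the factors involving $t$ omitted, and the argument below only simplifies.

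Let $\xi\in W$. The function $t$ extends to a neighbourhood of $\xi$ in the total space $\cC^{\an}$. So does the lift of $j$, because $\pi$ is a local isomorphism. We extend $h_k$ by means of \eqref{eq:units}. On a sufficiently small affinoid neighbourhood $V$ of $\xi$, the functions $t$ and $1-t$ are units and $\sup_V|h_k|<1$. Hence the series for $\Log(1+h_k)$ converges in $\cO(V)$, and
\[
F\coloneqq\sum_k\Big(\big(\Log(c_k)+\Log(1+h_k)\big)a_k+\val(c_k)\,b_k\Big)
\]
is analytic on $V$. Define periods
\[
a\coloneqq\sum m_ka_k,\quad a'\coloneqq\sum m'_ka_k,\quad b\coloneqq\sum m_kb_k,\quad b'\coloneqq\sum m'_kb_k.
\]
By Lemma~\ref{lem:toric}, at every $\Kb$-point of $V$ we have
\[
\log j-F=\Log(t)\,a+\Log(1-t)\,a'+\val(t)\,b+\val(1-t)\,b'.
\]
The ultrametric inequality shows that $V$ is the union of the three affinoid subdomains
\[
\{|1-t|=1\},\qquad\{|t|=1\},\qquad\{|t|=|1-t|\}.
\]
On these, $\log j-F$ lies in the span of $a$, $a'$ and, respectively, $b$, $b'$ or $b+b'$.

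Since $C^{\an}$ is compact, it is covered by the interiors of finitely many of the affinoids $V$. Since $\cC\to S$ is proper, they also cover the preimage of a smaller closed polydisc around $s_0$. Restricting to this polydisc gives the required cover.
\end{proof}

\section{Specialization of independence}\label{sec:spec}

We now prove the theorems of the introduction. Proposition~\ref{prop:cover} places all dependent tuples near a maximally degenerate fibre in finitely many affinoids. The results of Section~\ref{sec:toolbox} will show that the images of these affinoids in the base are small.

\subsection{Toolbox: Transcendence and null sets}\label{sec:toolbox}
The first tool says that logarithms of moving points remain independent modulo a small number of periods.

\begin{prop}\label{prop:trans}
Assume hypotheses \textup{(i)} and \textup{(ii)} of Theorem~\ref{thm:spec}. Let $L/K$ be a finite extension, and let $B\subset S(L)$ be a coordinate ball. Let $x_1,\dots,x_n$ be pairwise disjoint analytic sections of $\cC$ over $B$, and let $u_1,\dots,u_r$ be periods which are linearly independent at every point of $B$. If $r+2n\leqslant g$, then
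\begin{equation}\label{eq:wedge}
u_1\wedge\dots\wedge u_r\wedge\log j(x_1)\wedge\dots\wedge\log j(x_n)
\end{equation}
does not vanish identically on $B$.
\end{prop}

We deduce this from the following case of the Ax--Schanuel theorem for principal bundles.

\begin{thm}[{\cite[Thm.~A]{BCFN}}]\label{thm:AS}
Let $G$ be a connected complex algebraic group with perfect Lie algebra. Let $P\to X$ be a principal $G$-bundle over a smooth irreducible variety, with a flat algebraic principal connection whose leaves are Zariski dense. Let $W\subset P$ be a closed algebraic subvariety, and let $A$ be an irreducible component of the intersection of $W$ with a leaf. If the projection of $A$ is Zariski dense in $X$, then
\[
\dim W\geqslant\dim A+\dim G.
\]
\end{thm}

\begin{rmk}
In \cite{BCFN}, the group is only required to be \textit{sparse}, meaning that no proper Lie subalgebra $\mathfrak{h}$ of $\mathfrak{g}=\Lie G$ has algebraic hull $\mathfrak{g}$. This holds when $\mathfrak{g}$ is perfect, because such a subalgebra would contain $[\mathfrak{h},\mathfrak{h}]=[\mathfrak{g},\mathfrak{g}]$. Density of the leaves means that the Galois group of the connection is $G$.
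\end{rmk}

\begin{proof}[Proof of Proposition~\ref{prop:trans}]
Put $N\coloneqq\dim S$. Shrink $B$ so that $x=(x_1,\dots,x_n)$ is given by convergent power series, and let $X$ be the Zariski closure of $x(B)$ in the $n$-th fibre power of $\cC\to S$. Then $X$ is geometrically irreducible, dominates $S$, and has dimension at most $N+n$. It does not change when $B$ is replaced by a smaller ball. We may therefore replace $X$ by a smooth affine open subset which avoids the diagonals and contains $x(B)$.

The tautological points give sections $\nu_1,\dots,\nu_n$ of $\cJ_X$. They are linearly independent over $\Z$ by hypothesis (ii). As $X$ is affine, they lift to algebraic sections $y_1,\dots,y_n$ of $\cJ^{\natural}_X$.

Let $P$ be the variety of tuples $(\xi,e,\ell_1,\dots,\ell_n)$, where $\xi\in X$, $e$ is a symplectic basis of $\cH_\xi$, and $\ell_i\in\cH_\xi$. It is a principal bundle over $X$ under
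\[
G\coloneqq V^{\oplus n}\rtimes\Sp(V),
\]
where $V$ is the standard symplectic space of dimension $2g$. The Lie algebra of $G$ is perfect. The equations
\begin{equation}\label{eq:connection}
\nabla e=0,\qquad\nabla\ell_i=y_i^{\ast}\theta
\end{equation}
define a flat algebraic principal connection on $P$.

\smallskip
\noindent\textit{Step 1: The complex leaves are Zariski dense.}
Over $\CC$, a solution of \eqref{eq:connection} is given by a suitably normalized basis of the period lattice and by complex logarithms of the $y_i$. Let $G'\subset G$ be the Zariski closure of its monodromy group. It is defined over $\Q$, and it suffices to show that $G'=G$.

The image of $\pi_1(X(\CC))$ has finite index in $\pi_1(S(\CC))$, so $G'$ surjects onto $\Sp(V)$ by hypothesis (i). Since $V$ is absolutely irreducible, we have $G'\cap V^{\oplus n}=V\otimes R$ for some subspace $R\subset\Q^n$. Suppose that $R\neq\Q^n$, and choose a nonzero vector $(q_i)\in\Z^n$ orthogonal to $R$. Under the map $(v_i)\mapsto\sum q_iv_i$, the group $G'$ is sent to a Levi subgroup of $V\rtimes\Sp(V)$, which is conjugate to $\Sp(V)$. Hence the monodromy cocycle of the section $\nu\coloneqq\sum q_i\nu_i$ is a coboundary over $\Q$. In other words, the normal function $\nu$ has trivial rational cohomology class. The local system has no nonzero invariants, so the theorem of the fixed part implies that $\nu$ is torsion; see \cite{Andre}. This contradicts the independence of the $\nu_i$.

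\smallskip
\noindent\textit{Step 2: A lower bound.}
After shrinking $B$, choose a horizontal symplectic basis $e$ of $\cH$ over $B$. By \eqref{eq:ode}, the $p$-adic analytic map
\[
\varphi\coloneqq\big(x,e,\log y_1(x),\dots,\log y_n(x)\big)\colon B\to P
\]
is horizontal. We may assume that it is given by convergent power series. Let $W\subset P$ be the Zariski closure of its image, which is irreducible.

Through $\Kb\simeq\CC$, the Taylor series of $\varphi$ at a point $b\in B$ defines a smooth formal germ of dimension $N$ in the complex variety $P$. Being horizontal, it lies in the formal completion of the complex leaf through $\varphi(b)$. It also lies in $W$. It is therefore contained in the completion of an irreducible component $A$ of the intersection of $W$ with this leaf. We have $\dim A\geqslant N$, and the projection of $A$ is Zariski dense by the definition of $X$. Theorem~\ref{thm:AS} gives
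\begin{equation}\label{eq:lower}
\dim W\geqslant N+\dim G.
\end{equation}

\noindent\textit{Step 3: An upper bound.}
Each $u_k$ is the image in $\cL$ of a constant linear combination of the vectors of $e$. The same combination defines an algebraic section $u_k(\xi,e)$ of the pullback of $\cL$ to $P$. These $r$ sections are independent on a dense open subset of $W$.

Suppose that \eqref{eq:wedge} vanishes identically. On this open subset, the images of $\ell_1,\dots,\ell_n$ in the $(g-r)$-dimensional space
\[
\cL_\xi/\langle u_1(\xi,e),\dots,u_r(\xi,e)\rangle
\]
are then linearly dependent. For fixed $(\xi,e)$, this condition has codimension $g-r-n+1$ in $\cH_\xi^{\oplus n}$. Consequently,
\[
\dim W\leqslant(N+n)+\dim G-(g-r-n+1).
\]
Together with \eqref{eq:lower}, this gives $g\leqslant r+2n-1$, contrary to the assumption.
\end{proof}

The second tool controls the image of an affinoid, taking into account its points over all finite extensions.

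\begin{lem}\label{lem:null}
Let $\D$ be a closed polydisc of dimension $N$ over $K$. Let $Z$ be a reduced affinoid over a finite extension $K'$ of $K$, and let $f\colon Z\to\D_{K'}$ be a morphism. Suppose that $df$ has rank less than $N$ on a dense Zariski open subset of the smooth locus. Then $f(Z(\Kb))\cap\D(K)$ is closed and has measure zero.
\end{lem}

\begin{proof}
The Berkovich space $Z$ is compact, so its image is closed. The fibre over a point of $\D(K)$ is a strict affinoid, and it has a $\Kb$-point whenever it is nonempty. This proves the first assertion.

Affinoid algebras are excellent, so $Z$ admits a proper surjective resolution $\widetilde{Z}\to Z$ by \cite{Temkin}. The map $\widetilde{Z}\to\D_{K'}$ has rank less than $N$ on a dense open subset, and hence everywhere. By noetherian induction, $\widetilde{Z}$ is a finite union of smooth Zariski locally closed subspaces $Y$, on each of which the map has constant rank less than $N$.

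Let $L/K'$ be a finite extension. By the constant rank theorem, the image of $Y(L)$ is covered by countably many $L$-analytic submanifolds of $L^N$ of positive codimension. Near a point of $K^N$, such a submanifold lies in the zero set of a nonzero convergent power series over $L$. Expanding its coefficients in a basis of $L/K$, we see that its zeros in $K^N$ are zeros of a nonzero convergent power series over $K$. They therefore have measure zero. There are only countably many finite extensions $L\subset\Kb$, so the second assertion follows.
\end{proof}

\subsection{Proofs of the main theorems}

\subsubsection{Proof of Theorem~\ref{thm:spec}}
Take $\D$, $V_\alpha$, $F_\alpha$ and $u_{\alpha,k}$ as in Proposition~\ref{prop:cover}. They are defined over a finite extension of $K$. After shrinking, we may assume that $\D$ is a polydisc in local coordinates defined over $K$. Put $U\coloneqq\D(K)$ and $N\coloneqq\dim S$.

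Fix a tuple of indices $I=(\alpha_1,\dots,\alpha_n)$. Among the $3n$ periods $u_{\alpha_i,k}$, choose a maximal generically independent subset $u_1,\dots,u_r$. Let $\Delta_I\subset\D$ be the proper closed analytic subset on which they become dependent. Outside $\Delta_I$, they span the same space as all the $u_{\alpha_i,k}$. Moreover,
\[
r+2n\leqslant 5n\leqslant g.
\]
In the affinoid $V_{\alpha_1}\times_{\D}\dots\times_{\D}V_{\alpha_n}$, consider the closed analytic subset defined by
\begin{equation}\label{eq:locus}
u_1\wedge\dots\wedge u_r\wedge F_{\alpha_1}(x_1)\wedge\dots\wedge F_{\alpha_n}(x_n)=0.
\end{equation}
Let $Z_I$ be the reduced union of those irreducible components which are not contained in any diagonal $\{x_i=x_k\}$. Write $f_I\colon Z_I\to\D$ for the projection.

We claim that $f_I$ has generic rank less than $N$ on every component. Otherwise, it is a submersion at a smooth point which lies outside the diagonals and outside $f_I^{-1}(\Delta_I)$. This point is defined over some finite extension $L$, so $f_I$ has an analytic section $(x_1,\dots,x_n)$ through it over a small ball in $\D(L)$. Along this section, Proposition~\ref{prop:cover} allows us to replace each $F_{\alpha_i}(x_i)$ in \eqref{eq:locus} by $\log j(x_i)$. This contradicts Proposition~\ref{prop:trans}, and the claim follows.

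There are finitely many tuples $I$. By Lemma~\ref{lem:null}, the set
\[
E\coloneqq U\cap\bigcup_I\Big(\Delta_I(\Kb)\cup f_I\big(Z_I(\Kb)\big)\Big)
\]
is closed and has measure zero.

Now let $s\in U$, and suppose that $\sum q_ij(x_i)=0$ for distinct points $x_1,\dots,x_n\in\cC_s(\Kb)$ and integers $q_i$, not all zero. Choose $I$ with $x_i\in V_{\alpha_i}$ for every $i$. If $s\notin\Delta_I$, then taking logarithms shows that
\[
\sum q_iF_{\alpha_i}(x_i)\in\langle u_1(s),\dots,u_r(s)\rangle.
\]
Thus $(x_1,\dots,x_n)$ satisfies \eqref{eq:locus}. As it lies on no diagonal, it belongs to $Z_I$. In either case $s\in E$. \qed

\subsubsection{Proof of Theorem~\ref{thm:main}}
Fix a prime $p$. Let $S$ be the variety of nonsingular ternary forms of degree $d$ over $\Q_p$, with its universal curve, and put $n\coloneqq d-3$. For $d\geqslant 10$, we have
\[
g-5n=\frac{d^2-13d+32}{2}>0.
\]
The monodromy group has finite index in $\Sp_{2g}(\Z)$ by \cite{Beauville}. The other two hypotheses of Theorem~\ref{thm:spec} hold by Proposition~\ref{prop:plane} and Example~\ref{ex:honeycomb}. We obtain a congruence class
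\[
U=\{F\mid F\equiv F_0\bmod p^e\}
\]
of forms over $\Z_p$ and a closed subset $E\subset U$ of measure zero, such that every form in $U\setminus E$ defines a smooth $(d-3)$-independent curve.

Since $E$ is compact, it is covered by finitely many congruence classes of arbitrarily small total measure. The integral forms in $E$ therefore have density zero, whereas those in $U$ have positive density. For a curve over $\Q$, the isomorphism $\Qb_p\simeq\CC$ identifies its geometric points with its complex points. The assertion about intersections now follows from Lemma~\ref{lem:support}. \qed

\subsubsection{Proof of Theorem~\ref{thm:moduli}}
Let $S$ be the moduli space of curves of genus $g$ with symplectic level-three structure. It is smooth and geometrically irreducible over $\Q(\zeta_3)$, and the monodromy group of its universal curve has finite index in $\Sp_{2g}(\Z)$. Hypothesis (ii) holds for $n=\lfloor g/5\rfloor$ by Example~\ref{ex:moduli}.

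Choose a connected trivalent graph of genus $g$ without loops. It is the dual graph of a stable curve over $\mathbb{F}_p$ with smooth rational components. A smoothing over $\Z_p$ is maximally degenerate, and defines a point $s_0\in S(K)$ for some finite extension $K/\Q_p$. Theorem~\ref{thm:spec} then gives a nonempty open subset of $S(K)$ over which all fibres are $n$-independent.

Choose \'etale coordinates defined over $\Q(\zeta_3)$ near a point of this open set. The nearby points with rational coordinates are defined over $\Qb$, and they are Zariski dense in $S$. Applying Lemma~\ref{lem:support} to divisors of functions and of pluricanonical forms completes the proof. \qed

\end{document}
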